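\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Gaussian tails for the number of ovals of a random plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of ovals of a Kostlan random plane curve of degree $d$ concentrates exponentially at the optimal speed $d$. The probability of at least $m$ ovals is $\exp(-\Theta(m^2/d))$, from just above the mean up to a constant times $d^2$. In particular, maximal curves have probability at most $e^{-cd^3}$, which improves the rate $e^{-cd}$ of Gayet--Welschinger and Diatta--Lerario. The same results hold for the planar Bargmann--Fock field, and answer for this field a question of Sodin. Concentration is obtained from isoperimetry and a translation estimate, as in the generalized Fernique theorem of Friz and Oberhauser. The translation estimate holds off an exceptional set, which we control by a new bound on clusters of small ovals.
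\end{abstract}

\section{A Fernique Theorem for Nodal Counts}

Let $P$ be a real form of degree $d$ in three variables with the Kostlan distribution, that is, centered Gaussian with covariance $\langle X,X'\rangle^d$. Let $b_0$ be the number of components of the curve $\{P=0\}\subset\R P^2$. Harnack's inequality allows $b_0$ to be as large as $(d-1)(d-2)/2+1$, whereas by a theorem of Nazarov and Sodin \cite{NS16} the ratio $b_0/(2\pi d)$ converges in $L^1$ to a constant $\nu>0$. We shall see that between these two scales $b_0$ has a Gauss tail: for large $d$,
\[
e^{-Cm^2/d}\le \mathbb{P}(b_0\ge m)\le e^{-cm^2/d}\qquad\text{if }(2\pi\nu+\varepsilon)d\le m\le ad^2 .
\]
The count $b_0$ is a discontinuous functional on a Gaussian space, and we approach it through Borell's inequality \cite[Theorem 4.3]{Ledoux}. Below, $(E,H,\mu)$ is an abstract Wiener space, $\mathcal K$ is the unit ball of $H$, and $\Phi$ is the standard normal distribution function.

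\begin{theorem}[Borell]\label{ThBorell}
If $\mathcal A\subset E$ is a Borel set with $\mu(\mathcal A)\ge\Phi(t)$, then for $r\ge0$ the inner measure of $\mathcal A+r\mathcal K$ is at least $\Phi(t+r)$.
\end{theorem}

Friz and Oberhauser \cite{FO} showed that this gives a Gauss tail to any almost surely finite measurable functional which satisfies a translation estimate in the directions of $H$. We need their argument in a form which tolerates an exceptional set of positive measure.

\begin{theorem}\label{ThFernique}
Let $\varphi:E\to[0,\infty]$ be measurable and let $\mathcal A,\Omega$ be Borel sets with $\mu(\mathcal A)\ge1/4$. Suppose that
\begin{equation}\label{EqTranslation}
\varphi(\omega+h)\le L+\sigma|h|_H\qquad\text{whenever }\omega\in\mathcal A,\ h\in H,\ \omega+h\in\Omega .
\end{equation}
Then $\mu\big(\varphi>L+\sigma(r+1)\big)\le e^{-r^2/2}+\mu(\Omega^c)$ for all $r\ge0$.
\end{theorem}

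\begin{proof}
The Borel set $\{\varphi\le L+\sigma(r+1)\}\cup\Omega^c$ contains $\mathcal A+(r+1)\mathcal K$. Since $\Phi(-1)<1/4$, its measure is at least $\Phi(r)\ge1-e^{-r^2/2}$.
\end{proof}

We treat the projective and the Euclidean plane together. Let $M$ be either $\R^2$, in which case we put $d=\infty$, or $\R P^2$ with the metric of the sphere of radius $\sqrt d$. The window $W$ is an open disc in the first case and all of $M$ in the second, and $V$ is its area. For $p\in M$ define a chart $\pi_p:\R^2\to M$ and a weight $w$ by
\[
\pi_p(z)=p+z,\quad w(z)=e^{-|z|^2/2},\qquad\text{or}\qquad
\pi_p(z)=\Big[e_0+\frac{z_1e_1+z_2e_2}{\sqrt d}\Big],\quad w(z)=\Big(1+\frac{|z|^2}{d}\Big)^{-d/2},
\]
where $(e_0,e_1,e_2)$ is an orthonormal frame with $p=[e_0]$. The map $\pi_p$ is injective and $1$-Lipschitz, and $B(p,\rho)\subset\pi_p(\{|z|<2\rho\})$ if $\rho\le\sqrt d$.

Let $f=f[\omega]$ be a smooth function on $M$ which depends linearly on $\omega\in E$. (On $\R P^2$ we mean a function of parity $(-1)^d$ on the sphere.) We make two assumptions. First, for each $p$ we have $f\circ\pi_p=wF_p$, where $F_p$ is the entire function
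\begin{equation}\label{H1}
F_p(z)=\sum_{|\alpha|\le d}\sigma_\alpha\xi_{p,\alpha}z^\alpha,\qquad e^{-|\alpha|}\le\alpha!\,\sigma_\alpha^2\le1,
\end{equation}
and, for fixed $p$, the $\xi_{p,\alpha}\in E^*$ are independent standard Gaussians. Second,
\begin{equation}\label{H2}
\big|\E F_p(z)F_{p'}(z')\big|\le\exp\Big(3|z|^2+3|z'|^2-\tfrac1{10}\dist(p,p')^2\Big),\qquad z,z'\in\C^2 .
\end{equation}
The critical values of an entire function form a countable set, and $F_p(0)$ is independent of the other coefficients. So, almost surely, $\nabla F_p\ne0$ on the complex zero set of $F_p$, and $Z=\{f=0\}$ is a smooth curve. Let $N$ be the number of components of $Z$ contained in $W$. The letters $c,C$ denote positive absolute constants which may change from line to line.

\begin{theorem}\label{ThMain}
Assume (\ref{H1}) and (\ref{H2}), and let $\mathfrak m$ be a median of $N$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there are $c_\varepsilon,V_\varepsilon>0$, depending only on $\varepsilon$, such that
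\[
\mu\big(|N-\mathfrak m|>\varepsilon V\big)\le e^{-c_\varepsilon V}\qquad\text{for }V\ge V_\varepsilon .
\]
\item[(ii)] There is an absolute constant $a>0$ such that
\[
e^{-Cm^2/V}\le\mu(N\ge m)\le e^{-cm^2/V}\qquad\text{for }CV\le m\le aV^2 .
\]
\end{enumerate}
\end{theorem}

The obstacle to (\ref{EqTranslation}) is the presence of small ovals, whose number is not controlled by the growth of the function. For example, $y^2-\delta\sin(\ell x)$ has of order $\ell$ ovals in the unit disc, however small $\delta>0$ is. The next four propositions show that such clusters are rare.

Let $\rho\in\{1,2,4,\dots\}$, $k=\rho^2$ and $G_p(z)=F_p(2\rho z)$. Write $\|g\|$ for the supremum of $|g|$ on the ball $\{z\in\C^2:|z|\le60\}$. Given points $p_1,\dots,p_J$, put $G_j=G_{p_j}$. An entire function is called real if it is real on $\R^2$.

\begin{proposition}\label{PropSeparated}
\begin{enumerate}
\item[(a)] There is an absolute constant $C_0$ such that $\E\|G_p\|^2\le e^{C_0k}$ and, if the $p_j$ are $\frac12$-separated, $\sum_j\|G_j[h]\|^2\le e^{C_0k}|h|_H^2$ for all $h\in H$.
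\item[(b)] For $A\ge1$ there are $\Lambda,B$ with the following property. If $\Lambda\rho\le\sqrt d$, the $p_j$ are $\Lambda\rho$-separated and the $q_j$ are real polynomials of degree at most $Ak$, then some $h\in H$ satisfies
\[
\sum_j\|G_j[h]-q_j\|^2\le e^{-2Ak}\sum_j\|q_j\|^2,\qquad |h|_H^2\le e^{Bk}\sum_j\|q_j\|^2 .
\]
\item[(c)] For $b\ge1$ there are $\Lambda,C_b$ with the following property. Let $\Lambda\rho\le\sqrt d$ and let the $p_j$ be $\Lambda\rho$-separated. Let $\Theta_j$ be linear maps from real entire functions to $\R^{n_j}$ with $|\Theta_jg|\le e^{bk}\|g\|$. Suppose that every $v\in\R^{n_j}$ equals $\Theta_jq$ for a real polynomial $q$ of degree at most $bk$ with $\|q\|\le e^{bk}|v|$. Then $(\Theta_jG_j)_j$ has a density bounded by $\exp(C_bk\sum_jn_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|z|,|z'|\le61$, assumption (\ref{H2}) gives
\begin{equation}\label{EqKernel}
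|\E G_i(z)G_j(z')|\le\exp\big(Ck-\tfrac1{10}\dist(p_i,p_j)^2\big).
\end{equation}
For $\frac12$-separated points, $\sum_i\exp(-\dist(p_i,p_j)^2/20)\le C$. Recall also that $h\in H$ corresponds to a Gaussian variable $\eta$ with $\E\eta^2=|h|_H^2$ and $G_j[h]=\E[\eta G_j]$.

(a) The first bound follows from (\ref{EqKernel}) and the mean value property. For the second, choose $z_j$ such that $a_j=G_j[h](z_j)$ has modulus $\|G_j[h]\|$. Then $\sum|a_j|^2=\E[\eta\sum\bar a_jG_j(z_j)]$. Now apply Cauchy--Schwarz, (\ref{EqKernel}) and Schur's test.

(b) Take $\Lambda^2\ge A$, so that $Ak\le d$. The coefficients of $G_j$ are $s_\alpha\xi_{p_j,\alpha}$, where $s_\alpha=\sigma_\alpha(2\rho)^{|\alpha|}$. By (\ref{H1}), $s_\alpha^2\ge A^{-Ak}$ for $|\alpha|\le Ak$. If $q_j=\sum q_{j,\alpha}z^\alpha$, put $\eta_j=\sum q_{j,\alpha}s_\alpha^{-1}\xi_{p_j,\alpha}$, so that $\E[\eta_jG_j]=q_j$. By Cauchy's formula, $\eta_j$ is the integral of $G_j$ against a complex measure on the unit torus of total mass at most $e^{C_Ak}\|q_j\|$. Thus, with $a_{ij}=\exp(C_A'k-\dist(p_i,p_j)^2/10)$,
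\[
|\E\eta_i\eta_j|\le a_{ij}\|q_i\|\|q_j\|,\qquad\|\E[\eta_jG_i]\|\le a_{ij}\|q_j\| .
\]
For large $\Lambda$ we have $\sum_{i\ne j}a_{ij}\le Ce^{C_A'k-\Lambda^2k/20}\le e^{-Ak}$. By Schur's test, the element $h$ corresponding to $\sum_j\eta_j$ has both properties.

(c) Given $v=(v_j)$, choose the polynomials $q_j$ and apply (b) with $A=2b+1$. We obtain $h$ with
\[
|(\Theta_jG_j[h])_j-v|\le e^{-k}|v|\le|v|/2,\qquad |h|_H\le e^{(B/2+b)k}|v| .
\]
By Cauchy--Schwarz, $\sum_j\langle v_j,\Theta_jG_j\rangle$ has variance at least $\frac14e^{-(B+2b)k}|v|^2$. This bounds the covariance matrix from below, and hence the density from above.
\end{proof}

The second proposition is deterministic. It says that many ovals force the derivative to be small at the zeros on many complex lines. Counting tangencies by the Poincar\'e--Lelong formula is an idea of Gayet and Welschinger \cite{GW}, which we use here locally.

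For a real entire function $g$, let $n(g)$ be the number of components of $\{z\in\R^2:|z|\le2,\ g(z)=0\}$ which meet the open unit disc. For $\theta\in[0,\pi)$ let $e_\theta=(\cos\theta,\sin\theta)$, and use the coordinates $z=xe_\theta^\perp+ye_\theta$ on $\C^2$. Put
\[
\Psi^\kappa_{g,\theta}(x)=\max_{S}\sum_{y\in S}\log\frac1{|\partial_yg(x,y)|},\qquad
Q=\big\{x\in\C:\ |\re x|\le5,\ \tfrac1{10}\le\im x\le5\big\}.
\]
Here $S$ ranges over all sets, possibly empty, of at most $\kappa$ simple zeros of $g(x,\cdot)$ in $\{|y|<10\}$.

\begin{proposition}\label{PropDeterministic}
There is an absolute constant $L_0$ with the following property. Let $g$ be a real entire function with $\nabla g\neq0$ on $Y=\{g=0\}\subset\C^2$. Suppose that $\|g\|\le1$ and $\max_{|z|\le1}|g|\ge e^{-s}$, where $s\ge1$. Then
\[
n(g)\le Cs+C\int_0^\pi\!\!\int_Q\Psi^{L_0s}_{g,\theta}(x)\dd A(x)\dd\theta .
\]
\end{proposition}

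\begin{proof}
We use a standard consequence of the Riesz representation and Harnack's inequality. Let $u\le0$ be subharmonic on $\{|\zeta|<40\}$, and let $t=-\max_{|\zeta|\le10}u$. Then the Riesz mass of $\{|\zeta|\le10\}$ is at most $Ct$, and so is $\int_I|u|$ for every segment $I$ in this disc.

Apply this to $v(x)=\log\max_{|y|\le10}|g(x,y)|$ and to $\log|g(x,\cdot)|$. For every $\theta$ and $|x|\le10$, the function $g(x,\cdot)$ has at most $C|v(x)|$ zeros in $\{|y|\le10\}$. Moreover, for segments $I,I'$ in the disc of radius $10$,
\begin{equation}\label{EqRemez}
\int_I|v|\le Cs,\qquad\int_I\int_{I'}\big|\log|g|\big|\le Cs .
\end{equation}

A component counted by $n(g)$ which reaches the circle $|z|=2$ projects onto an interval of length at least $1/\sqrt2$ on one of the coordinate axes. Integrating the number of zeros over horizontal and vertical lines, we see that there are at most $Cs$ such components. The remaining ones are closed curves in $\{|z|<2\}$. Let $n'$ be their number.

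Define
\[
\chi(z)=\big(9-\re(z_1^2+z_2^2)\big)_+^3\;\psi(|\im z|),
\]
where $\psi\ge0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The function $\chi$ is $C^2$ and is supported in $\{|z|\le5\}$. It is at least $1$ on the real disc of radius $2$, and it is plurisubharmonic on $\{|\im z|<1\}$. Therefore its Laplacian on the Riemann surface $Y$ satisfies
\[
\Delta_Y\chi\ge-C\,1_{Y'},\qquad Y'=Y\cap\{|z|\le5,\ |\im z|\ge1\}.
\]
Each of the $n'$ closed curves contains a zero of the derivative $\partial_\phi g$ in any given real direction $e_\phi$. For all but countably many $\phi$, this derivative does not vanish identically on any component of $Y$. By Cauchy's estimate $|\nabla g|\le1/2$ on $\{|z|\le5\}$, so the Poincar\'e--Lelong formula on $Y$ gives
\[
2\pi n'\le\int_Y\log|\partial_\phi g|\,\Delta_Y\chi\dd A\le C\int_{Y'}\log\frac1{|\partial_\phi g|}\dd A .
\]
One of the real vectors $\re\nabla g$, $\im\nabla g$ has length at least $|\nabla g|/2$. Hence the average of $\log(1/|\partial_\phi g|)$ over $\phi$ is at most $\log(4/|\nabla g|)$, and
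\begin{equation}\label{EqGradient}
n'\le C\int_{Y'}\log\frac1{|\nabla g|}\dd A .
\end{equation}

Fix $z\in Y'$ and a unit tangent vector $\tau$ to $Y$ at $z$. Call $\theta$ good for $z$ if the coordinate $x=z\cdot e_\theta^\perp$ satisfies $|\im x|\ge1/10$, if $|\tau\cdot e_\theta^\perp|\ge1/20$, and if $g(x,\cdot)$ has at most $L_0s$ zeros in $\{|y|\le10\}$. Each of the first two conditions fails on a set of $\theta$ of measure less than $1/2$.

For the third, (\ref{EqRemez}) bounds the integral of $|\log|g||$ over the translate by $z$ of the real unit disc. So, for a large absolute $L'$, the set of $\theta$ with $|g|<e^{-L's}$ on all of $z+[-1,1]e_\theta$ has measure at most $1$. For the other $\theta$ we have $|v(x)|\le L's$, and the third condition holds with $L_0=CL'$. Thus the good directions have measure at least $1$.

The map $z\mapsto x$ from $Y$ to $\C$ has area Jacobian $|\tau\cdot e_\theta^\perp|^2$, and a point for which $\theta$ is good is a simple zero of $g(x,\cdot)$. Since $|\partial_yg|\le|\nabla g|$, Fubini's theorem and the area formula bound the integral in (\ref{EqGradient}) by
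\[
400\int_0^\pi\int_{|x|\le5,\ |\im x|\ge1/10}\Psi^{L_0s}_{g,\theta}(x)\dd A(x)\dd\theta .
\]
The integrand is invariant under $x\mapsto\bar x$, and the claim follows.
\end{proof}

We now come to the main estimate. Its proof uses the Kac--Rice formula together with divided differences, a combination familiar from moment bounds such as those of \cite{AL,GS}. Here the number of points grows, and we weight each tuple so that the singularity of the density cancels.

\begin{proposition}\label{PropCrowded}
There are absolute constants $K,\Lambda$ with the following property. Call $B(p,\rho)$ crowded if it meets more than $K\rho^4$ components of $Z$. If $\rho\ge2$ is a power of $2$, $\Lambda\rho\le\sqrt d$, and $p_1,\dots,p_J$ are $\Lambda\rho$-separated, then
\[
\mu\big(B(p_j,\rho)\text{ is crowded for all }j\big)\le e^{-J\rho^6/4}.
\]
\end{proposition}

\begin{proof}
We use Proposition \ref{PropSeparated}(c) for two absolute values of $b$, and take for $\Lambda$ the larger of the resulting constants. Put $C_1=C_0/2+3$ and $g_j=e^{-C_1k}G_j$. The ball $B(p_j,\rho)$ meets at most $n(g_j)$ components of $Z$. Call $j$ \emph{large} if $\|g_j\|>1$, \emph{small} if $\max_{|z|\le1}|g_j|<e^{-C_2k}$, and \emph{regular} if it is neither. The constant $C_2$ is chosen below.

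\emph{Large indices.} By Proposition \ref{PropSeparated}(a), the functional $\varphi=(\sum_j\|G_j\|^2)^{1/2}$ satisfies (\ref{EqTranslation}) with
\[
\Omega=E,\qquad L^2=2Je^{C_0k},\qquad\mathcal A=\{\varphi\le L\},\qquad\sigma^2=e^{C_0k}.
\]
Take $r^2=2Jk^3$ in Theorem \ref{ThFernique}. Outside a set of measure $e^{-Jk^3}$ we get $\varphi^2\le16Jk^3e^{C_0k}$, and then fewer than $J/3$ indices are large.

\emph{Small indices.} Let $\Theta_j$ list the Taylor coefficients of degree at most $k$. There are at least $k^2/2$ of them, and Proposition \ref{PropSeparated}(c) applies with an absolute $b$. If $j$ is small, each of these coefficients of $G_j$ is at most $2^ke^{(C_1-C_2)k}$ in modulus. So we can fix $C_2\ge1$ such that, for every set $S$ of indices,
\begin{equation}\label{EqSmall}
\mu(\text{all }j\in S\text{ are small})\le e^{-k^3|S|}.
\end{equation}

\emph{Regular indices.} Put $\kappa=\lfloor L_0C_2k\rfloor$. Fix $\theta$ and a point $x_1\in Q$ with $\re x_1\le-5+10/k$, and let $x_l=x_1+10(l-1)/k$ for $1\le l\le k$. We claim that, uniformly in $\theta$ and $x_1$,
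\begin{equation}\label{EqLines}
\E\Big[1_{\{\|g_j\|\le1\ \forall j\in S\}}\exp\Big(\sum_{j\in S}\sum_{l=1}^k\Psi^\kappa_{g_j,\theta}(x_l)\Big)\Big]\le e^{Ck^3|S|}.
\end{equation}

Fix integers $0\le\kappa_{jl}\le\kappa$, with sum $n\le\kappa k|S|$. Let $O\subset\C^n$ consist of the tuples $\mathbf y=(y_{jli})_{i\le\kappa_{jl}}$ with $|y_{jli}|<10$ whose entries are distinct for each fixed $(j,l)$. On $O$ define
\[
\Xi(\mathbf y)=\big(g_j(x_l,y_{jli})\big)_{j,l,i},\qquad
D(\mathbf y)=\prod_{j,l}\prod_{i<i'}|y_{jli}-y_{jli'}|^2,\qquad
\Pi(\mathbf y)=\prod_{j,l,i}|\partial_yg_j(x_l,y_{jli})| .
\]

We first bound the density of $\Xi(\mathbf y)$. Let $\Theta_jg$ list, for all $l$ and $i\le\kappa_{jl}$, the divided differences of $g(x_l,\cdot)$ at the nodes $y_{jl1},\dots,y_{jli}$. By Cauchy's formula on $|y|=40$, each of them is at most $2\|g\|$ in modulus.

Conversely, let complex values $v$ for these differences be prescribed. Let $r_l(y)$ be the corresponding Newton polynomials, which are bounded by $e^{Ck}|v|$ on $|y|\le60$. Let $\ell_l(x)$ be the Lagrange polynomial for the $2k$ nodes $x_1,\bar x_1,\dots,x_k,\bar x_k$ which equals $1$ at $x_l$. We have
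\[
\prod_{l'\ne l}|x_l-x_{l'}|=(10/k)^{k-1}(l-1)!\,(k-l)!\ge e^{-Ck},\qquad|x_l-\bar x_{l'}|\ge\tfrac15,
\]
so $|\ell_l|\le e^{Ck}$ on $|x|\le60$. Add to $\sum_l\ell_l(x)r_l(y)$ the polynomial with conjugate coefficients, which vanishes on every line $x=x_l$. The result is a real polynomial $q$ of degree at most $2k+\kappa$ with $\Theta_jq=v$ and $\|q\|\le e^{Ck}|v|$.

By Proposition \ref{PropSeparated}(c), $(\Theta_jg_j)_{j\in S}$ has a density on $\C^n$ bounded by $e^{Ckn}$. The values are obtained from the divided differences by a triangular linear map with real determinant $D(\mathbf y)$. Hence $\Xi(\mathbf y)$ has a density bounded by $e^{Ckn}/D(\mathbf y)$.

The real Jacobian of $\mathbf y\mapsto\Xi(\mathbf y)$ is $\Pi(\mathbf y)^2$. Let $\mathcal Z$ be the set of zeros of $\Xi$ in $O$ at which $\Pi>0$, and let $v_\delta$ be the volume of a ball of radius $\delta$ in $\C^n$. The inverse function theorem and Fatou's lemma give
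\begin{equation}\label{EqKacRice}
\E\sum_{\mathbf y\in\mathcal Z}\frac{D(\mathbf y)}{\Pi(\mathbf y)^2}
\le\liminf_{\delta\to0}\int_OD(\mathbf y)\,\frac{\mu(|\Xi(\mathbf y)|<\delta)}{v_\delta}\dd\mathbf y\le(100\pi)^ne^{Ckn}.
\end{equation}

Now suppose that $\|g_j\|\le1$ for all $j\in S$, and let $\mathbf y\in\mathcal Z$. The quotient $g_j(x_l,y)/\prod_i(y-y_{jli})$ is entire and bounded by $1$ on $|y|=40$, hence also inside this circle. Evaluating it at the nodes and multiplying, we get $\Pi(\mathbf y)\le D(\mathbf y)$. So each term on the left of (\ref{EqKacRice}) is at least $1/\Pi(\mathbf y)$. The exponential in (\ref{EqLines}) equals $1/\Pi(\mathbf y)$ for some choice of the $\kappa_{jl}$ and some $\mathbf y\in\mathcal Z$. There are $(\kappa+1)^{k|S|}$ choices of the $\kappa_{jl}$, and summing over them proves (\ref{EqLines}).

If $\theta$ and $x_1$ are chosen uniformly, the average of $\sum_l\Psi^\kappa_{g_j,\theta}(x_l)$ is $k$ times the average of $\Psi^\kappa_{g_j,\theta}(x)$ over $[0,\pi)\times Q$. For regular $j$, Proposition \ref{PropDeterministic} with $s=C_2k$ shows that this is at least $ck\,n(g_j)-Ck^2$. Jensen's inequality and (\ref{EqLines}) therefore give
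\[
\E\Big[1_{\{\text{all }j\in S\text{ regular}\}}\exp\Big(ck\sum_{j\in S}n(g_j)\Big)\Big]\le e^{Ck^3|S|}.
\]
By Markov's inequality we can fix $K$ such that
\begin{equation}\label{EqRegular}
\mu\big(\text{all }j\in S\text{ are regular with }n(g_j)>Kk^2\big)\le e^{-k^3|S|}.
\end{equation}

If all $J$ balls are crowded, one of the three classes contains at least $J/3$ indices. Summing (\ref{EqSmall}) and (\ref{EqRegular}) over $S$, we bound the probability by $e^{-Jk^3}+2^{J+1}e^{-Jk^3/3}$. Since $k\ge4$, this is at most $e^{-Jk^3/4}$.
\end{proof}

For each $\rho\in\{1,2,4,\dots\}$ fix a maximal $\rho/2$-separated subset $\mathcal N_\rho$ of $W$. The balls $B(p,\rho)$, $p\in\mathcal N_\rho$, cover $W$, and $|\mathcal N_\rho|\le C(1+V/\rho^2)$. Let $X_\lambda$ be the number of components of $Z$ which meet a crowded ball $B(p,\lambda)$ with $p\in\mathcal N_\lambda$.

\begin{proposition}\label{PropScales}
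If $V\ge1$, $\lambda\ge2$ is a power of $2$, and $\Lambda\lambda\le\sqrt d$, then $\E\exp(c\lambda^2X_\lambda)\le e^{CV}$.
\end{proposition}

\begin{proof}
Let $\rho$ run over the powers of $2$ with $\lambda\le\rho\le\sqrt d/\Lambda$, and let $J_\rho$ be the number of crowded balls $B(p,\rho)$, $p\in\mathcal N_\rho$. Each ball at scale $\rho$ lies in a parent ball at scale $2\rho$. Starting from a crowded ball at scale $\lambda$, follow the parents as long as they are crowded. If the last crowded ball has radius $\rho$, its parent meets at most $16K\rho^4$ components. If $d<\infty$ and we reach the largest admissible $\rho$, we use instead Harnack's bound $X_\lambda\le d^2\le(2\Lambda\rho)^4$. Thus
\[
X_\lambda\le C\sum_\rho\rho^4J_\rho .
\]
This also holds if the chain never stops, since the right side is then infinite.

Split $\mathcal N_\rho$ into $I$ classes which are $\Lambda\rho$-separated, where $I$ is an absolute constant. Let $J_{\rho,i}$ count the crowded balls in the $i$-th class. Expanding the product $\prod_p(1+e^{\rho^6/8}1_{\{B(p,\rho)\text{ crowded}\}})$ and using Proposition \ref{PropCrowded}, we find
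\[
\E\exp(\rho^6J_{\rho,i}/8)\le\big(1+e^{-\rho^6/8}\big)^{|\mathcal N_\rho|}\le e^{CV}.
\]
Now apply H\"older's inequality with the weights $(\lambda/\rho)^2/(2I)$, whose sum over $(\rho,i)$ is less than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
\emph{Part (i).} We may assume $\varepsilon<1$. By Proposition \ref{PropScales} we can fix $\lambda=\lambda(\varepsilon)$ such that, for large $V$, the event
\[
\Omega=\{Z\text{ is smooth and }X_\lambda\le\varepsilon V\}
\]
has measure at least $1-e^{-V}$. A unit ball meets at most $C$ of the balls $B(p,\lambda)$, $p\in\mathcal N_\lambda$. Hence, on $\Omega$,
\begin{equation}\label{EqUniform}
\text{a subset of $W$ covered by $u$ unit balls meets at most $\varepsilon V+C\lambda^4u$ components of $Z$.}
\end{equation}

Let $0<\beta<1$. Call $p\in\mathcal N_1$ unstable if $\max(|f|,|\nabla f|)<\beta$ somewhere in $B(p,1)$. We bound the probability of this, using the notation $G_p$ with $\rho=1$. If $p$ is unstable and $\|G_p\|\le t$, where $t\ge1$, then $|F_p|+|\nabla F_p|\le Ct\beta$ at a point of a fixed grid of mesh $\beta$ in $\{|z|\le2\}$. At each grid point, $(F_p,\nabla F_p)$ has a density bounded by $C$, as we see from (\ref{H1}) by conditioning on the coefficients with $|\alpha|\ge2$. So $p$ is unstable with probability at most
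\[
Ct^{-2}+C\beta^{-2}(t\beta)^3,
\]
which is $C\beta^{2/5}$ for $t=\beta^{-1/5}$. We can therefore fix $\beta=\beta(\varepsilon)$ such that, with probability at least $7/8$, at most $\varepsilon\lambda^{-4}V$ points are unstable. Let $\Omega'$ be the intersection of this event with $\Omega$.

We claim that for $\omega\in\Omega'$ and $h\in H$ with $\omega+h\in\Omega$,
\begin{equation}\label{EqShift}
|N(\omega+h)-N(\omega)|\le C\varepsilon V+\sigma^2|h|_H^2,\qquad\sigma^2=C\lambda^4\beta^{-2}.
\end{equation}
By Proposition \ref{PropSeparated}(a) and Cauchy's estimate, $\max(|f[h]|,|\nabla f[h]|)$ exceeds $\beta/8$ somewhere in at most $C\beta^{-2}|h|_H^2$ of the balls $B(p,1)$, $p\in\mathcal N_1$. Let $U$ be the union of these balls, of the balls which are unstable for $\omega$, and of $M\setminus W$.

Put $f_t=f[\omega+th]$ for $t\in[0,1]$. At a zero of $f_t$ outside $U$ we have $|f_0|<\beta$, hence $|\nabla f_0|\ge\beta$ and $|\nabla f_t|\ge7\beta/8$. The time-dependent vector field $-f[h]\nabla f_t/|\nabla f_t|^2$ transports these zeros along the family $\{f_t=0\}$, with speed at most $1/7$. Its flow maps the components of $\{f_0=0\}$ at distance more than $1$ from $U$ injectively to components of $\{f_1=0\}$ contained in $W$. The backward flow does the same with $f_0$ and $f_1$ interchanged.

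The points of $W$ within distance $1$ of $U$ are covered by
\[
C\big(\varepsilon\lambda^{-4}V+\beta^{-2}|h|_H^2+\sqrt V\big)
\]
unit balls. Applying (\ref{EqUniform}) to both $\omega$ and $\omega+h$, we obtain (\ref{EqShift}) for $V\ge V_\varepsilon$.

For each choice of sign, take $\varphi=(\pm(N-\mathfrak m))_+^{1/2}$ and $\mathcal A=\Omega'\cap\{\varphi=0\}$. Then $\mu(\mathcal A)\ge1/4$ for large $V$, and (\ref{EqShift}) gives the translation estimate (\ref{EqTranslation}) with $L=\sqrt{C\varepsilon V}$. Theorem \ref{ThFernique} with $r+1=\sqrt{\varepsilon V}/\sigma$ yields
\[
\mu(|N-\mathfrak m|>C\varepsilon V)\le2e^{-r^2/2}+2e^{-V}.
\]
Since $C$ is absolute, (i) follows.

\emph{Part (ii), upper bound.} If $\lambda^2\le V$, then $N\le K\lambda^4|\mathcal N_\lambda|+X_\lambda\le C_3V\lambda^2+X_\lambda$. Let $\lambda$ be the largest power of $2$ with $C_3V\lambda^2\le m/2$. For $CV\le m\le aV^2$, with $C$ large and $a$ small, we have $2\le\lambda\le\min(\sqrt V,\sqrt d/\Lambda)$ and $\lambda^2\ge cm/V$. By Proposition \ref{PropScales},
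\[
\mu(N\ge m)\le\mu(X_\lambda\ge m/2)\le e^{CV-c\lambda^2m}\le e^{-cm^2/V}.
\]

\emph{Part (ii), lower bound.} Let $\rho\ge2$, let $T_k$ be the Chebyshev polynomial, and put
\[
q(z)=T_k(z_1)+T_k(z_2)-1,\qquad\text{so that }\|q\|\le e^{6k}.
\]
The lines on which $T_k(z_1)=-1$ or $T_k(z_2)=-1$ bound $(k/2-1)^2\ge k^2/16$ rectangles in $[-1,1]^2$. In each of them $q\le-1$ on the boundary and $q=1$ at an interior point.

Take $\Lambda\ge6$ and $B$ from Proposition \ref{PropSeparated}(b) with $A=8$. If $\rho^2\le cV$, there are $J$ points which are $\Lambda\rho$-separated and satisfy $B(p_j,3\rho)\subset W$, with $cV/k\le J\le CV/k$. Put $t=e^{-(B/2+6)k}$ and $q_j=tq$. We obtain $h$ with $|h|_H^2\le J$ such that $\|G_j[h]-tq\|<t/2$ for at least half of the $j$.

Consider the symmetric set
\[
\mathcal D=\big\{|\xi_{p_j,\alpha}|\le2^{|\alpha|}te^{-64k}/10\text{ for all }j,\alpha\big\}.
\]
By (\ref{H1}), $s_\alpha\le4^{-|\alpha|}e^{64k}$, so on $\mathcal D$ we have $|G_j|\le2t/5$ on $[-1,1]^2$. For $\omega\in h+\mathcal D$ and at least half of the $j$, each rectangle therefore contains a component of the zero set of $G_j$. Thus $N\ge Jk^2/32\ge cVk$ on $h+\mathcal D$.

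By \v{S}id\'ak's inequality \cite{Sidak}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. For each $j$, the $O(k^2)$ slabs with $|\alpha|\le Ck$ have measure at least $e^{-Ck}$ each, and the product over the remaining ones is at least $c$. Hence $\mu(\mathcal D)\ge e^{-CJk^3}$. The Cameron--Martin formula and the symmetry of $\mathcal D$ give
\[
\mu(N\ge cVk)\ge\mu(h+\mathcal D)\ge e^{-|h|_H^2/2}\mu(\mathcal D)\ge e^{-CVk^2}.
\]
Choose the smallest $\rho\ge2$ with $cVk\ge m$. Then $k\le Cm/V$, so this $\rho$ is admissible if $a$ is small, and the lower bound follows.
\end{proof}

\section{Applications}

In each example we verify (\ref{H1}) and (\ref{H2}), and then locate the median by the law of large numbers of Nazarov and Sodin \cite{NS16}. This states that, for both fields below, $N/V$ converges in $L^1$ as $V\to\infty$ to the same constant $\nu>0$.

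\subsection{The Bargmann--Fock field}

Let $E$ be the Hilbert space of real sequences $(\omega_\alpha)_{\alpha\in\mathbb N^2}$ with $\sum2^{-|\alpha|}\omega_\alpha^2<\infty$. Let $\mu$ be the standard product Gaussian measure, so that $H=\ell^2$. The field
\[
f(z)=e^{-|z|^2/2}\sum_\alpha\omega_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad z\in\R^2,
\]
is stationary with covariance $e^{-|z-z'|^2/2}$. Let $N_R$ be the number of components of its zero set contained in $B(0,R)$.

\begin{proposition}\label{PropBF}
There is $a>0$ such that for every $\varepsilon>0$, with constants $c,C$ depending on $\varepsilon$ and for all large $R$,
\begin{align*}
&\mathbb P\big(|N_R-\nu\pi R^2|>\varepsilon R^2\big)\le e^{-cR^2},\\
&e^{-Cm^2/R^2}\le\mathbb P(N_R\ge m)\le e^{-cm^2/R^2}\qquad\text{for }(\nu\pi+\varepsilon)R^2\le m\le aR^4 .
\end{align*}
Moreover, the unit disc meets more than $m$ components with probability at most $Ce^{-cm^{3/2}}$.
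\end{proposition}

\begin{proof}
Extend $f$ holomorphically and put $F_p(z)=e^{z\cdot z/2}f(p+z)$, where the dot is the bilinear product. Then
\[
\E F_p(z)F_{p'}(z')=\exp\big(-\tfrac12|p-p'|^2-(p-p')\cdot(z-z')+z\cdot z'\big).
\]
For $p=p'$ this gives (\ref{H1}) with $\sigma_\alpha^2=1/\alpha!$. In general, with $r=|p-p'|$, its modulus is at most
\begin{equation}\label{EqCov}
\exp\big(-\tfrac12r^2+r(|z|+|z'|)+|z||z'|\big)\le\exp\big(-\tfrac14r^2+3|z|^2+3|z'|^2\big),
\end{equation}
which gives (\ref{H2}).

Since $\mathfrak m/V\to\nu$, the first estimate follows from Theorem \ref{ThMain}(i). For $m\ge CV$ the second is Theorem \ref{ThMain}(ii). For the remaining $m$, the ratio $m^2/V$ is comparable to $V$. The upper bound then follows from the first estimate, and the lower bound from the case $m=CV$. The last assertion is Proposition \ref{PropCrowded} with $J=1$ and $K\rho^4$ comparable to $m$.
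\end{proof}

\begin{remark}
Isoperimetry was first applied to nodal counts by Nazarov and Sodin \cite{NS09}, who proved exponential concentration for random spherical harmonics. The division into stable and unstable balls in our proof of Theorem \ref{ThMain}(i) is theirs. See \cite{Rozenshein,Priya} for other Laplace eigenfunctions. In that setting the Faber--Krahn inequality rules out small components and gives the analogue of (\ref{EqUniform}) deterministically. The problem of proving concentration when small components are present is posed in \cite{Sodin}. For zeros of a class of analytic processes on the line it was solved by Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ}.
\end{remark}

\begin{remark}
For the Bargmann--Fock field, the earlier exponential estimates known to us concern lower deviations only and have a smaller speed \cite{RV,BMR}. On the upper side, the results of \cite{AL,GS} on critical points give finiteness of all moments of the local count, for much more general fields, but no exponential moment. The lower bound in Proposition \ref{PropBF} shows that the speed $R^2$ in the first estimate cannot be improved.
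\end{remark}

\subsection{Kostlan curves}

Now let $E=H$ be the space of real forms of degree $d$ in three variables, with orthonormal basis $\sqrt{d!/\gamma!}\,X^\gamma$, $|\gamma|=d$. Let $\mu$ be its standard Gaussian measure. This is the distribution of the form $P$ with which we began.

\begin{proposition}\label{PropKostlan}
There is $a>0$ such that for every $\varepsilon>0$, with constants $c,C$ depending on $\varepsilon$ and for all large $d$,
\begin{align*}
&\mathbb P\big(|b_0-2\pi\nu d|>\varepsilon d\big)\le e^{-cd},\\
&e^{-Cm^2/d}\le\mathbb P(b_0\ge m)\le e^{-cm^2/d}\qquad\text{for }(2\pi\nu+\varepsilon)d\le m\le ad^2 .
\end{align*}
\end{proposition}

\begin{proof}
Put $f(X)=P(X/\sqrt d)$ on the sphere of radius $\sqrt d$, so that $N=b_0$ and $V=2\pi d$. Then $F_p(z)=P(e_0+(z_1e_1+z_2e_2)/\sqrt d)$. By orthogonal invariance this has independent coefficients with
\[
\alpha!\,\sigma_\alpha^2=\prod_{i<|\alpha|}\Big(1-\frac id\Big)\in[e^{-|\alpha|},1],\qquad|\alpha|\le d,
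\]
which is (\ref{H1}). Let $\vartheta\in[0,\pi/2]$ be the angle between $p$ and $p'$, and put $r=\sqrt d\sin\vartheta$. Then
\[
|\E F_p(z)F_{p'}(z')|\le\Big(\cos\vartheta+\frac{(|z|+|z'|)\sin\vartheta}{\sqrt d}+\frac{|z||z'|}d\Big)^d .
\]
Since $\cos\vartheta\le1-r^2/(2d)$, this is bounded by the left side of (\ref{EqCov}). As $r\ge\frac2\pi\dist(p,p')$, we obtain (\ref{H2}). We conclude as in Proposition \ref{PropBF}.
\end{proof}

\begin{remark}
Diatta and Lerario \cite{DL} approximate $P$ by a form of lower degree without changing its topology. For plane curves this gives bounds of the form $d^Ce^{-cm/d}$ for $\mathbb P(b_0\ge m)$. Such an approximation can fail because of a single almost singular point. Proposition \ref{PropCrowded} instead uses many near-singularities at once, which accounts for the additional factor $m$ in the exponent.
\end{remark}

\subsection{Rarefaction of curves with many ovals}

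Taking $m$ of order $d^2$ in Proposition \ref{PropKostlan} and using monotonicity in $m$, we obtain the following.

\begin{proposition}
For every $\delta>0$ there is $c>0$ such that $\mathbb P(b_0\ge\delta d^2)\le e^{-cd^3}$ for all large $d$. In particular, a Kostlan curve attains Harnack's bound with probability at most $e^{-cd^3}$. If $\delta\le a$, then also $\mathbb P(b_0\ge\delta d^2)\ge e^{-Cd^3}$ for all large $d$.
\end{proposition}

\begin{remark}
Exponential rarefaction of maximal and almost maximal curves was discovered by Gayet and Welschinger \cite{GW}, with the rate $e^{-cd}$. It was extended to hypersurfaces in \cite{DL} and \cite{Ancona}. These results allow ambient varieties or dimensions which we do not treat. The speed $d^3$ is known for macroscopic deviations of the volume distribution of a random complex plane curve \cite{SZZ}. That estimate does not control $b_0$, since a small perturbation of a double curve can have many ovals while remaining equidistributed.
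\end{remark}

\begin{remark}
We do not prove a matching lower bound for the probability of attaining Harnack's bound exactly. Our argument is also confined to dimension two, since Proposition \ref{PropDeterministic} uses that the complex zero set is a Riemann surface.
\end{remark}

\end{document}
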